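\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\proof}{\noindent{\it Proof.} \ }
\newcommand{\qed}{\hfill{\bf q.e.d.}\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{On finite generation of symbolic Rees rings of three-dimensional cusps
and simple closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
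\maketitle

\begin{abstract}
We determine all divisorial ideals with Noetherian symbolic Rees ring in the local
ring of a three-dimensional Tsuchihashi cusp attached to a closed hyperbolic surface
$\Sigma$. We also determine all those which have a Zariski decomposition.
A divisor class is given by an integral cocycle $\tau$ and a character $\rho$ of
$\pi_1(\Sigma)$. It has a Zariski decomposition exactly when the geodesic lamination
of $\tau$ is a union of closed curves. Its symbolic Rees ring is Noetherian exactly
when, in addition, $\rho$ has finite order on each piece cut out by these curves.
Thus the Noetherian classes are organized by the curve complex of $\Sigma$.
Using a Markov type equation over the dual numbers, we find integral cocycles whose
laminations are not unions of closed curves.
\end{abstract}

\section{Introduction}

Let $R$ be a Noetherian normal local domain, and let $I\subset R$ be a divisorial ideal.
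We write $I^{(n)}$ for the reflexive hull of $I^n$. Up to isomorphism, the ring
\[
R_s(I)=\bigoplus_{n\ge0}I^{(n)}T^n
\]
depends only on the divisor class of $I$. We consider the problem of describing the
set of classes for which $R_s(I)$ is Noetherian.

This problem goes back to Rees~\cite{Rees}. He found a non-Noetherian example on the cone
over an elliptic curve, and so disproved Zariski's generalization of Hilbert's fourteenth
problem. If $R$ is the local ring of a complex klt singularity, then $R_s(I)$ is always
Noetherian, by the minimal model program~\cite{BCHM}. Rees' example shows that log
canonical singularities behave differently.

A weaker property than finite generation is the existence of a Zariski decomposition on
some birational model. It always exists on surfaces~\cite{Zar}.
Cutkosky~\cite{Cut} showed that irrational coefficients are needed in dimension three.
Nakayama~\cite{Nak} found a big divisor in dimension four which has no Zariski decomposition.
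The local version of the question concerns the nef envelopes of Boucksom, de Fernex and
Favre~\cite{BdFF}. In dimension three, Lesieutre~\cite{Les} found a real divisor without
Zariski decomposition, but it is neither big nor rational.

In this paper, we solve both the finite generation problem and the Zariski decomposition
problem for all divisor classes of an infinite family of isolated log canonical threefold
singularities. These are the cusps of Tsuchihashi~\cite{Tsu} whose cone is a light cone.
Such a cusp is built from a closed hyperbolic surface $\Sigma$.

On the other hand, Mess~\cite{Mess} attached a convex domain in Minkowski space, and a measured
geodesic lamination on $\Sigma$, to every affine deformation of $\pi_1(\Sigma)$.
Our main observation is that this domain is the asymptotic Newton polyhedron of the
symbolic powers of a divisorial ideal. Reading orders of vanishing from a convex set is
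familiar in the toric setting (cf.\ \cite{Nak}, \cite{BdFF}). Modifications of cusps defined by
rational hyperplanes go back to Looijenga~\cite{Loo}.

In Section~\ref{sec2}, we recall the cusps and list their divisorial ideals.

In Section~\ref{sec3}, we give short proofs of the facts on Mess' domains that we need,
and define simplicial cocycles (cf.\ Definition~\ref{simp}).

In Section~\ref{sec4}, we shall prove the classification (cf.\ Theorem~\ref{main}).
It shows that, for the trivial character, the Noetherian classes are the lattice points of a
dense union of cones of at most half the dimension of the ambient space
(cf.\ Corollary~\ref{curvecx}).

Such a union might contain every lattice point. In Section~\ref{sec5}, we shall show by an
arithmetic argument that this is not always so (cf.\ Theorem~\ref{example}).

In Section~\ref{sec6}, we explain how the local examples give big divisors on projective
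threefolds.

\section{Divisorial ideals of cusps}\label{sec2}

We work over $\C$. Let $N\simeq\Z^3$ be a lattice with an integral symmetric bilinear
form $(\ ,\ )$ of signature $(1,2)$. Let $M\subset N_\Q$ be its dual lattice.
Let $C$ be one of the two components of $\{v\in N_\R\mid (v,v)>0\}$. We set
\[
|v|=\sqrt{(v,v)},\qquad \HH=\{v\in C\mid |v|=1\}.
\]
Then $\HH$ is the hyperbolic plane. We do not distinguish a subset of $\HH$ from the
cone over it.

Throughout, $\Gamma\subset SO(N)$ is a torsion-free subgroup which preserves $C$, such that
$\Sigma=\HH/\Gamma$ is compact. Let $g$ be the genus of $\Sigma$.

Consider the torus with characters $z^m$ $(m\in M)$. Define $\ord z\in N_\R$ by
$(m,\ord z)=-\log|z^m|$. For $r\ge0$, we set
\[
U_r=\{z\mid \ord z\in C,\ |\ord z|>r\}.
\]
An {\em admissible fan} is a $\Gamma$-invariant rational fan with support $C\cup\{0\}$
and finitely many orbits of cones.

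We use the following construction of Tsuchihashi (\cite{Tsu}, \cite[Chapter 4]{Oda}).
Admissible fans exist, and each has a nonsingular admissible subdivision.
Let $\tilde E$ be the boundary of the toric variety of such a fan. The group $\Gamma$ acts freely and
properly on the open set $U_0\cup\tilde E$. We set
\[
Y=(U_0\cup\tilde E)/\Gamma,\qquad E=\tilde E/\Gamma .
\]
There is a proper map $\pi:Y\to V$ which contracts $E$ to an isolated normal singular point
$o$, and is an isomorphism elsewhere. The space $V$ does not depend on the fan. The sets
$U_r/\Gamma$ form a basis of punctured neighborhoods of $o$.

In the rest of this paper, $R$ is the analytic local ring $\cO_{V,o}$.
The invariant volume form of the torus descends to $Y$. Hence $K_Y=-E$ for a nonsingular
fan, and the singularity is log canonical.

Let $\tau:\Gamma\to M_\R$ be a cocycle, i.e., $\tau_{\gamma\delta}=\tau_\gamma+\gamma\tau_\delta$.
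It defines an affine action $\gamma*m=\gamma m+\tau_\gamma$ on $M_\R$.
A {\em $\tau$-function} is a continuous function $\varphi:C\to\R$, homogeneous of degree one, such that
\[
\varphi(\gamma v)=\varphi(v)+(\tau_\gamma,\gamma v)\qquad(\gamma\in\Gamma,\ v\in C).
\]

Assume that $\tau$ is integral, i.e., has values in $M$. Let $\rho:\Gamma\to\C^\times$ be a character.
Then $\Gamma$ acts on holomorphic functions on $U_r$ by $z^m\mapsto\rho(\gamma)z^{\gamma*m}$.
We denote by $I(\tau,\rho)$ the $R$-module of germs at $o$ of invariant functions.
Its elements are the Laurent series $\sum c_mz^m$ which converge on some $U_r$ and satisfy
\begin{equation}\label{inv}
c_{\gamma*m}=\rho(\gamma)c_m .
\end{equation}

Let $h$ be a $\tau$-function which agrees with an element $m_\sigma\in M$ on each cone $\sigma$ of
an admissible fan. On a nonsingular fan such an $h$ exists, because rays have trivial
stabilizers. The toric line bundle with local generators $z^{m_\sigma}$ is equivariant for the above
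action. It descends to a line bundle $L(h,\rho)$ on $Y$.

The module $I(\tau,\rho)$ consists of the sections of $L(h,\rho)$ on punctured neighborhoods of $o$.
So it is the reflexive hull of $(\pi_*L(h,\rho))_o$. In particular, it is isomorphic to a
divisorial ideal $I$, and
\[
R_s(I)\simeq\bigoplus_{n\ge0}I(n\tau,\rho^n).
\]

\begin{Lemma}\label{all}
Every divisorial ideal of $R$ is isomorphic to some $I(\tau,\rho)$.
\end{Lemma}

\proof
Fix a nonsingular admissible fan. The ideal gives a line bundle on a punctured neighborhood
of $o$, which extends to a line bundle $L$ near $E$. Let $\tilde L$ be the pull-back of $L$ to $\tilde E$.

Each component of $\tilde E$ is a smooth complete toric surface. So the degrees of $\tilde L$ on its
toric curves are the bends of an integral piecewise linear function on the star of the
corresponding ray. This function is unique up to $M$. Since $\HH$ is simply connected,
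these functions glue to a function $h$ on $C$. The bends of $h$ are $\Gamma$-invariant.
Hence $h$ is a $\tau$-function for an integral cocycle $\tau$.

The pull-back of $L\otimes L(h,1)^{-1}$ is trivial on every component of $\tilde E$.
The dual complex of $\tilde E$ is a triangulation of $\HH$, so this pull-back is trivial on
$\tilde E$. An equivariant structure on the trivial bundle is a character. Therefore
$L|_E\simeq L(h,\rho)|_E$ for some $\rho$.

It remains to see that a line bundle which is trivial on $E$ is trivial near $E$.
We have $R^1\pi_*\cO_Y(-E)=R^1\pi_*\omega_Y=0$ by the Grauert--Riemenschneider theorem.
So $(R^1\pi_*\cO_Y)_o\to H^1(E,\cO_E)$ is injective. The germ of $Y$ along $E$ has the same integral
cohomology as $E$. The assertion follows by comparing the two exponential sequences.
\qed

\section{Concave functions and simple closed geodesics}\label{sec3}

In this section, $\tau$ is a real cocycle. The two lemmas below belong to the theory of
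Mess~\cite{Mess}; see also Bonsante~\cite{Bon}. We include proofs in the form that we use.

The difference of two $\tau$-functions is $\Gamma$-invariant. So it is bounded by a constant times $|v|$.
In particular, it tends to zero at the nonzero points of $\partial C$.

\begin{Lemma}\label{smallest}
There is a smallest concave $\tau$-function $\varphi_\tau$.
\end{Lemma}

\proof
Take a smooth function $\beta$ on $\HH$ with compact support, whose translates have sum $1$. Then
\[
\psi(v)=\sum_{\gamma\in\Gamma}\beta(\gamma^{-1}v/|v|)\,(\tau_\gamma,v)
\]
is a smooth $\tau$-function. Its Hessian is $\Gamma$-invariant. The Hessian of $|v|$ is negative definite
on the tangent planes of $\HH$, and $\Sigma$ is compact. So, for a large constant $c$, the function
$\psi+c|v|$ is concave and $\psi-c|v|$ is convex.

Let $\varphi$ be any concave $\tau$-function. Then $\varphi-(\psi-c|v|)$ is concave, and it tends to zero at both
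ends of any chord of $C$. Hence it is non-negative. Thus the infimum of all such $\varphi$ is finite, and it is
again a concave $\tau$-function.
\qed

We set
\[
D_\tau=\{m\in M_\R\mid (m,v)\ge\varphi_\tau(v)\ \text{ for all } v\in C\},\qquad
e_m(v)=(m,v)-\varphi_\tau(v).
\]
The set $D_\tau$ is the closure of Mess' domain. We have
\[
D_{n\tau}=nD_\tau,\quad D_\tau+C\subset D_\tau,\quad
\varphi_\tau(v)=\min_{m\in D_\tau}(m,v),\quad e_{\gamma*m}(\gamma v)=e_m(v).
\]
If $K\subset C$ is compact, then $\varphi_\tau$ is bounded on a neighborhood of $K$. It follows that, for any $b$,
\begin{equation}\label{bdd}
\{m\in D_\tau\mid (m,v)\le b\ \text{ for some } v\in K\}\quad\text{is bounded.}
\end{equation}

A {\em multicurve} is a union of disjoint simple closed geodesics on $\Sigma$. It may be empty.
The components of its inverse image in $\HH$ are called {\em leaves}.
The closures of the components of the complement of the leaves are called {\em pieces}.

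\begin{Definition}\label{simp}
\begin{rm}
We say that $\tau$ is {\em simplicial} if there exist a multicurve and a concave $\tau$-function
which is linear on each piece.
\end{rm}
\end{Definition}

We call a function on $C$ {\em piecewise linear} if each compact subset of $\HH$ is covered by finitely many
polyhedral cones on which the function is linear.

\begin{Lemma}\label{PL}
\begin{enumerate}
\item The function in Definition~\ref{simp} is equal to $\varphi_\tau$.
\item The cocycle $\tau$ is simplicial if and only if $\varphi_\tau$ is piecewise linear.
\end{enumerate}
\end{Lemma}

\proof
Let $\varphi$ be as in Definition~\ref{simp}. On a piece $S$, the function $\varphi_\tau-\varphi$ is concave, and it
tends to zero at the ideal points of $S$. Since $S$ is the convex hull of its ideal points, we have
$\varphi_\tau\ge\varphi$ on $S$. This proves (1), and also the ``only if'' part of (2).

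Suppose that $\varphi_\tau$ is piecewise linear. Its maximal domains of linearity form a locally finite
$\Gamma$-invariant polyhedral decomposition of $\HH$. We claim that it has no vertex.

Assume that $x\in\HH$ is a vertex. Let $m$ be the average of the linear forms of the domains
containing $x$. Then $e_m$ is convex and non-negative, and it vanishes only on the ray through $x$.
Consider the bounded disc $\Delta=\{v\in C\mid (x,v)=1\}$. By convexity, there is $\delta>0$ such that
$e_m\ge\delta$ outside a compact subset of $\Delta$.

Put $m'=m-\frac{\delta}{2}x$. Then $(m',x)<\varphi_\tau(x)$, and $(m',v)>\varphi_\tau(v)$ outside a compact subset
of $\HH$. Therefore the minimum of $\varphi_\tau$ and all the linear forms $\gamma*m'$ is locally a finite minimum.
It is a concave $\tau$-function which is smaller than $\varphi_\tau$ at $x$. This is a contradiction.

Hence the edges of the decomposition are disjoint complete geodesics. They are locally finite and
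permuted by $\Gamma$, so they are the leaves of a multicurve.
\qed

Suppose that $\tau$ is simplicial. From now on, we use the multicurve along which $\varphi_\tau$ really bends.
For a piece $S$, let $\Gamma_S$ be its stabilizer, and let $u_S\in D_\tau$ be the linear form which agrees with
$\varphi_\tau$ on $S$. We have $u_{\gamma S}=\gamma*u_S$.

The quotient $S/\Gamma_S$ is a compact hyperbolic surface with geodesic boundary. So $\Gamma_S$ has no
nonzero invariant vector, and $u_S$ is the unique point fixed by $\Gamma_S$. In particular, $u_S$ is rational if
$\tau$ is rational.

Let $S$ and $S'$ meet along a leaf $\ell$. Then there is $w_\ell>0$ such that
\[
|(u_S-u_{S'},v)|=w_\ell\sinh\dist(v,\ell)\qquad(v\in\HH).
\]
We also have $\varphi_\tau\le\min(u_S,u_{S'})$. Put $u_\ell=(u_S+u_{S'})/2$.
There are finitely many orbits of leaves. So there is $w>0$ such that, for all $v\in\HH$,
\begin{equation}\label{gap}
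e_{u_S}(v)\ge w\sinh\dist(v,S),\qquad e_{u_\ell}(v)\ge w\sinh\dist(v,\ell).
\end{equation}
The function $e_{u_\ell}$ vanishes exactly on $\ell$. The stabilizer of $\ell$ preserves both sides of $\ell$.
Hence it is equal to the stabilizer of $u_\ell$, and it is contained in $\Gamma_S$.

\section{Finite generation and Zariski decompositions}\label{sec4}

In this section, $\tau$ is integral. For a Laurent series $f=\sum c_mz^m\neq0$ and $v\in C$, we set
\[
v(f)=\inf\{(m,v)\mid c_m\neq0\}.
\]

\begin{Lemma}\label{supp}
Let $f$ be a nonzero element of $I(\tau,\rho)$. Then all exponents of $f$ lie in $D_\tau$, and
$v\mapsto v(f)$ is piecewise linear.
\end{Lemma}

\proof
Some nonzero element of $R$ multiplies $f$ into $(\pi_*L(h,\rho))_o$. So $f$ is meromorphic along $\tilde E$.
Hence $v(f)$ is finite on all rays of the fan, and therefore on $C$.
By (\ref{inv}), $v\mapsto v(f)$ is a concave $\tau$-function. Thus $v(f)\ge\varphi_\tau(v)$.
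By (\ref{bdd}), the infimum is locally a minimum of finitely many linear forms.
\qed

By (\ref{bdd}), the initial form of $f$ with respect to $v$ is a Laurent polynomial.
So $v(ff')=v(f)+v(f')$. Since $\varphi_0=0$, each $v\in C$ gives a valuation which is non-negative on $R$.
For a module of series, we write $v(\cdot)$ for the minimum of the values of its elements.

We denote by $\Gamma_m$ the stabilizer of $m$ for the affine action.

\begin{Lemma}\label{theta}
Let $m\in D_\tau\cap M$, and assume $\rho(\Gamma_m)=1$. Suppose that there are $c>0$ and a non-empty closed set
$Z\subset\HH$, covered by the $\Gamma_m$-translates of a compact set, such that
\[
e_m(v)\ge c\sinh\dist(v,Z)\qquad(v\in\HH).
\]
Then $\theta_m=\sum_{\gamma\in\Gamma/\Gamma_m}\rho(\gamma)z^{\gamma*m}$ belongs to $I(\tau,\rho)$.
\end{Lemma}

\proof
We only have to prove convergence. Fix $v_0\in\HH$, and put $d(\gamma)=\dist(v_0,\gamma v_0)$.
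Each coset has a representative $\gamma$ with $d(\gamma)\le\dist(v_0,\gamma Z)+c_1$, where $c_1$ is a constant.

Since $\Sigma$ is compact, word length in $\Gamma$ is bounded by a linear function of $d(\gamma)$.
So the same holds for $\log|\rho(\gamma)|$. Let $\ord z$ range over a compact subset of $C$. Then
\[
|\rho(\gamma)z^{\gamma*m}|\le\exp\bigl(c_2(1+d(\gamma))-c_3\exp d(\gamma)\bigr)
\]
for some positive constants $c_2$, $c_3$. The number of $\gamma$ with $d(\gamma)\le t$ grows exponentially in $t$.
So the series converges locally uniformly on $U_0$.
\qed

\begin{Proposition}\label{limit}
For every $v\in C$, we have
\[
\lim_{n\to\infty}\frac1n\,v\bigl(I(n\tau,\rho^n)\bigr)=\varphi_\tau(v).
\]
\end{Proposition}

\proof
By subadditivity, the limit is equal to the infimum. It is at least $\varphi_\tau(v)$ by Lemma~\ref{supp}.

Let $m$ be a rational point of the open set $D_\tau+C$. Write $m=m'+\eta$ with $m'\in D_\tau$ and $\eta\in C$.
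On $\HH$, we have
\[
e_m(v')\ge(\eta,v')=|\eta|\cosh\dist(v',\eta/|\eta|).
\]
Since $e_m$ is $\Gamma_m$-invariant, $\Gamma_m$ is finite, and hence trivial.
Choose $n>0$ with $nm\in M$. We apply Lemma~\ref{theta} to $(n\tau,\rho^n)$, taking a point for $Z$.
It gives $\theta_{nm}\in I(n\tau,\rho^n)$ with $v(\theta_{nm})\le n(m,v)$.
Such points $m$ are dense in $D_\tau$, and the assertion follows.
\qed

\begin{Definition}\label{ZD}
\begin{rm}
Let $J$ be a divisorial ideal of a Noetherian normal local domain $A$.
A {\em Zariski decomposition} of $J$ is a pair $(Y',F)$ with the following properties.
\begin{itemize}
\item[(Z1)] $Y'$ is normal, and is projective and birational over $\Spec A$.
\item[(Z2)] $F$ is an effective $\R$-Cartier $\R$-divisor on $Y'$, and $-F$ is nef over $\Spec A$.
\item[(Z3)] $J^{(n)}=\{x\in A\mid \dv_{Y'}(x)\ge nF\}$ for all $n>0$.
\end{itemize}
\end{rm}
\end{Definition}

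If $R_s(J)$ is Noetherian, then $J^{(kn)}=(J^{(n)})^k$ for some $n>0$ and all $k$.
In this case, the normalized blow-up of $J^{(n)}$ gives a Zariski decomposition.

The next proposition is stated for a subring because we shall use it in Section~\ref{sec6}.

\begin{Proposition}\label{nec}
Let $A\subset R$ be a Noetherian normal local subring over which $R$ is flat. Let $J$ be a divisorial ideal
of $A$ with $JR\simeq I(\tau,\rho)$. If $J$ has a Zariski decomposition, then $\tau$ is simplicial.
\end{Proposition}

\proof
Write $JR=s\,I(\tau,\rho)$, where $s$ is a quotient of an element of $R$ by an element of $I(\tau,\rho)$.
By flatness, $J^{(n)}R=s^nI(n\tau,\rho^n)$. Hence Proposition~\ref{limit} gives
\begin{equation}\label{lim1}
\lim_{n\to\infty}\frac1n\,v(J^{(n)})=v(s)+\varphi_\tau(v).
\end{equation}

Let $(Y',F)$ be a Zariski decomposition. By (Z1), we can write $F=\sum a_iG_i$ with $a_i\in\R$, in such a way that
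$\cO_{Y'}(-G_i)=\mathfrak a_i\cO_{Y'}$ is ample for some ideal $\mathfrak a_i\subset A$.
By (Z3), the limit (\ref{lim1}) is at least $\sum a_iv(\mathfrak a_i)$.

Take rational numbers $a_i'>a_i$, and set $F'=\sum a_i'G_i$. Then $F'\ge F$, and $-F'$ is ample by (Z2).
For sufficiently divisible $n$, the sheaf $\cO_{Y'}(-nF')$ is generated by global sections.
These sections lie in $J^{(n)}$. So the limit is at most $\sum a_i'v(\mathfrak a_i)$.

Letting $a_i'$ tend to $a_i$, we obtain
\[
\varphi_\tau(v)=\sum a_iv(\mathfrak a_i)-v(s).
\]
The right-hand side is piecewise linear by Lemma~\ref{supp}. Hence $\tau$ is simplicial by Lemma~\ref{PL}.
\qed

\begin{Theorem}\label{main}
Let $I$ be a divisorial ideal of $R$. Choose $\tau$ and $\rho$ with $I\simeq I(\tau,\rho)$, as in Lemma~\ref{all}.
Then the following hold.
\begin{enumerate}
\item $I$ has a Zariski decomposition if and only if $\tau$ is simplicial.
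\item $R_s(I)$ is Noetherian if and only if $\tau$ is simplicial and $\rho(\Gamma_S)$ is finite for every piece $S$.
\end{enumerate}
\end{Theorem}

\proof
The ``only if'' part of (1) is Proposition~\ref{nec}.

We shall prove the ``only if'' part of (2). Suppose that $R_s(I)$ is Noetherian.
Then $I$ has a Zariski decomposition, so $\tau$ is simplicial. For some $n>0$, we have $I^{(kn)}=(I^{(n)})^k$
for all $k$. By Proposition~\ref{limit},
\[
v\bigl(I(n\tau,\rho^n)\bigr)=n\varphi_\tau(v)\qquad(v\in C).
\]
Take $v$ in the interior of a piece $S$. The only point of $nD_\tau$ at which this value is attained is $nu_S$.
So $z^{nu_S}$ occurs in some element of $I(n\tau,\rho^n)$. Since $\Gamma_S$ fixes $u_S$, the equation (\ref{inv}) gives
$\rho^n(\Gamma_S)=1$.

Next we shall prove the ``if'' part of (2). It is enough to show that a Veronese subring of $R_s(I)$ is
Noetherian, since the other summands of $R_s(I)$ are isomorphic to ideals of this subring.
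So we may replace $(\tau,\rho)$ by $(n\tau,\rho^n)$. Thus we may assume that all $u_S$ and $u_\ell$ lie in $M$, and
that $\rho(\Gamma_S)=1$ for all $S$.

The leaves lie in rational planes. Cutting an admissible fan along them, we get an admissible fan on whose
cones $\varphi_\tau$ is linear. Set $L=L(\varphi_\tau,\rho)$. By Lemma~\ref{supp}, we have
\[
I(k\tau,\rho^k)=(\pi_*L^{\otimes k})_o\qquad(k\ge0).
\]
By (\ref{gap}) and Lemma~\ref{theta}, the series $\theta_{u_S}$ and $\theta_{u_\ell}$ are sections of $L$.

Let $\sigma$ be a nonzero cone of the fan. On the corresponding torus orbit, a monomial $z^m$ with $m\in D_\tau$
is a nowhere vanishing section of $L$ if $e_m$ is zero on $\sigma$. Otherwise it vanishes identically there.
There are two cases.
\begin{itemize}
\item The relative interior of $\sigma$ lies in the interior of a piece $S$.
Then $z^{u_S}$ is the only term of $\theta_{u_S}$ which survives on the orbit.
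\item The cone $\sigma$ lies in a leaf $\ell$. The function $e_{\gamma*u_\ell}$ vanishes exactly on $\gamma\ell$.
So $z^{u_\ell}$ is the only term of $\theta_{u_\ell}$ which survives on the orbit.
\end{itemize}
Therefore $L$ is generated by sections near $E$. Since $\pi$ is proper, the ring
$\bigoplus_k(\pi_*L^{\otimes k})_o$ is finitely generated over $R$.

Finally, we shall prove the ``if'' part of (1). Write $I=s\,I(\tau,\rho)$. Choose $n$ and the fan as above, for the
pair $(\tau,1)$. Then $L(n\varphi_\tau,1)$ is generated by sections. The bundle $L=L(n\varphi_\tau,\rho^n)$ differs
from it by a flat bundle, so $L$ is nef on $E$.

Regard $s^n$ as a meromorphic section of $L^{-1}$, and let $nF$ be its divisor. Then $-F$ is nef.
The divisor $F$ is effective by (\ref{lim1}), and (Z3) holds by Lemma~\ref{supp}.
By Hironaka's Chow lemma, the normalized blow-up of some ideal of $R$ dominates $Y$.
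The pull-back of $F$ to this blow-up is algebraic by GAGA, and it is a Zariski decomposition.
\qed

Let $c$ be a simple closed geodesic on $\Sigma$. Fix a point of $\HH$ which lies on no leaf of $c$.
For a leaf $\ell$, let $n_\ell\in M$ be a primitive vector orthogonal to $\ell$. The function
\[
v\longmapsto-\sum_\ell|(n_\ell,v)|,
\]
where $\ell$ runs over the leaves separating $v$ from the fixed point, is concave.
It is a $\tau_c$-function for an integral cocycle $\tau_c$.

\begin{Corollary}\label{curvecx}
Let $\mathcal N$ be the union of the cones
\[
\R_{\ge0}[\tau_{c_1}]+\cdots+\R_{\ge0}[\tau_{c_k}]\ \subset\ H^1(\Gamma,M_\R)\simeq\R^{6g-6},
\]
where $c_1\cup\cdots\cup c_k$ runs over all multicurves.
\begin{enumerate}
\item The symbolic Rees ring of $I(\tau,1)$ is Noetherian if and only if $[\tau]\in\mathcal N$.
\item Each cone is simplicial of dimension $k\le3g-3$. Two of them meet in the cone of their common curves.
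\item The set $\mathcal N$ has measure zero, and its rational points are dense in $H^1(\Gamma,M_\R)$.
\end{enumerate}
\end{Corollary}

\proof
A concave function which is linear on the pieces is determined, up to a linear form, by its bends along
the leaves. So $\mathcal N$ is the set of simplicial classes, and (1) follows from Theorem~\ref{main}.

By Lemma~\ref{PL} (1), the curves and their coefficients can be recovered from $\varphi_\tau$.
This gives (2). It also gives the first half of (3), since there are countably many multicurves.

Mess~\cite{Mess} proved that bending is a continuous bijection from the space of measured geodesic
laminations onto $H^1(\Gamma,M_\R)$. Weighted multicurves are dense in that space (cf.\ \cite{PH}).
This gives the second half of (3).
\qed

\begin{Remark}
\begin{rm}
By (2), $\mathcal N$ is a realization of the cone over the curve complex of $\Sigma$.
On a klt singularity every class is Noetherian. Here every ray can be approximated by Noetherian classes,
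but these lie in a set with empty interior.
\end{rm}
\end{Remark}

\section{Integral cocycles which are not simplicial}\label{sec5}

\subsection{The group and the cocycles}

We set
\[
G(a,b,c)=\begin{pmatrix}1&3c&2b\\ 3c&3&3a\\ 2b&3a&2\end{pmatrix},\qquad
\Phi(a,b,c)=3a^2+4b^2+6c^2-12abc .
\]
Let $N$ have a basis $v_1,v_2,v_3$ with Gram matrix $G(1,1,1)$. This matrix has determinant $3$ and
signature $(1,2)$. We identify $N_\R$ isometrically with $\mathfrak{sl}_2(\R)$, with the form $(X,X')=-\frac12\tr(XX')$.

The matrices $J_i=v_i/|v_i|$ lie in $SL_2(\R)$ and satisfy $J_i^2=-1$. Conjugation by $J_i$ is the map
\[
x\longmapsto -x+\frac{2(x,v_i)}{(v_i,v_i)}\,v_i ,
\]
which preserves $N$. Put $A=-J_2J_3$ and $B=-J_3J_1$. Then $AB=-J_2J_1$, and
\[
\tr A=\sqrt6,\qquad \tr B=2\sqrt2,\qquad \tr AB=2\sqrt3 .
\]
Recall that $\tr[A,B]=x^2+y^2+z^2-xyz-2$, where $x$, $y$, $z$ are these three traces. Here it is zero.

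We use the following classical facts (cf.\ \cite{Gol}, \cite{Tak}, \cite{Bow}).
\begin{itemize}
\item[(F1)] Suppose that $x,y,z>2$ and $\tr[A,B]=0$. Then $A$ and $B$ generate a Fuchsian group
$\Gamma_0=\langle A,B\mid[A,B]^2\rangle$ in $PSL_2(\R)$. The quotient $\HH/\Gamma_0$ is a torus with one cone point,
of order two. The elements $A$, $B$ come from a basis of the fundamental group of the complement of the cone point.
\item[(F2)] Consider a simple closed curve on this punctured torus which is neither null-homotopic nor homotopic to the
puncture. It is represented by a word in $A$, $B$ whose trace occurs in a triple obtained from $(x,y,z)$ by the moves
\[
x\mapsto yz-x,\qquad y\mapsto xz-y,\qquad z\mapsto xy-z .
\]
This depends only on the identity $\tr PQ+\tr PQ^{-1}=\tr P\tr Q$. So it holds in $SL_2$ over any commutative ring.
\end{itemize}

Let $\Gamma$ be the kernel of the action of $\Gamma_0$ on $N/3N$. It is a torsion-free normal subgroup of finite index.
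So it defines a cusp as in Section~\ref{sec2}.

Let $s$, $t$ be integers, and let $\epsilon^2=0$. Since $G(1,1,1)$ is invertible, there are $w_i\in N_\Q$,
depending linearly on $(s,t)$, such that the vectors $v_i+\epsilon w_i$ have Gram matrix $G(a_0,b_0,c_0)$, where
\begin{equation}\label{start}
(a_0,b_0,c_0)=(1+2s\epsilon,\ 1-3s\epsilon,\ 1+t\epsilon).
\end{equation}
One checks that $\Phi(a_0,b_0,c_0)=1$.

Replace $v_i$ by $v_i+\epsilon w_i$ in the definitions of $J_i$, $A$ and $B$. We get
$A^\epsilon,B^\epsilon\in SL_2(\R[\epsilon])$, and the three traces become
\[
\sqrt6\,a_0,\qquad 2\sqrt2\,b_0,\qquad 2\sqrt3\,c_0 .
\]
The commutator has trace $2\Phi(a_0,b_0,c_0)-2=0$, so its square is $-1$. Thus we obtain a homomorphism
\[
\Gamma_0\longrightarrow PSL_2(\R[\epsilon]),\qquad \gamma\longmapsto(1+\epsilon\xi_\gamma)\gamma ,
\]
where $\xi$ is a cocycle with values in $N_\R$.

We check that $\xi$ is rational up to a scalar. We have $(w_i,v_i)=0$. So $J_i$ is replaced by
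\[
\Bigl(1-\epsilon\,\frac{[w_i,v_i]}{2(v_i,v_i)}\Bigr)J_i .
\]
The alternating form $([X,X'],X'')$ has value $\pm2$ on an orthonormal basis. Hence it has value $\pm2\sqrt3$ on
$(v_1,v_2,v_3)$, and $[N_\Q,N_\Q]\subset\sqrt3N_\Q$. Therefore $\xi$ has values in $\sqrt3N_\Q$.

Fix a positive integer $k$ such that $\tau(s,t)=k\xi/\sqrt3$ has values in $M$ for all integers $s$, $t$.

\subsection{A Markov type equation over the dual numbers}

In the coordinates $(x,y,z)=(\sqrt6\,a,\,2\sqrt2\,b,\,2\sqrt3\,c)$, the moves of (F2) become
\begin{equation}\label{moves}
a\mapsto4bc-a,\qquad b\mapsto3ac-b,\qquad c\mapsto2ab-c .
\end{equation}
They preserve the equation $\Phi=1$.

\begin{Lemma}\label{markov}
Assume $s\equiv1$ and $t\equiv-1\pmod 6$. Suppose that
$(a+\dot a\epsilon,\ b+\dot b\epsilon,\ c+\dot c\epsilon)$ is obtained from (\ref{start}) by the moves (\ref{moves}).
Then none of $\dot a$, $\dot b$, $\dot c$ is zero.
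\end{Lemma}

\proof
All six numbers are integers. The moves act on the dotted numbers by
\[
\dot a\mapsto4(b\dot c+c\dot b)-\dot a,\qquad
\dot b\mapsto3(a\dot c+c\dot a)-\dot b,\qquad
\dot c\mapsto2(a\dot b+b\dot a)-\dot c .
\]
Hence we always have $\dot a\equiv2\pmod4$ and $\dot c\equiv1\pmod2$. In particular, $\dot a\neq0$ and $\dot c\neq0$.

The following conditions modulo $3$ hold for (\ref{start}), and each move preserves them:
\[
b\not\equiv0,\qquad (a,c)\not\equiv(0,0),\qquad \dot b\equiv0,\qquad \dot a\equiv-a,\qquad \dot c\equiv-c .
\]
Assume $\dot b=0$. Dividing the coefficient of $\epsilon$ in $\Phi=1$ by $6$, we get
\[
(a-2bc)\dot a+2(c-ab)\dot c=0 .
\]
Since $b^2\equiv1\pmod3$, it follows that
\[
0\equiv a^2-4abc+2c^2\equiv(a-2bc)^2+c^2\pmod3 .
\]
So $a\equiv c\equiv0\pmod3$. This is a contradiction.
\qed

The derivative of the trace which appears below is, up to a nonzero factor, the Margulis invariant
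(cf.\ Goldman--Margulis~\cite{GM}).

\begin{Theorem}\label{example}
Assume $s\equiv1$ and $t\equiv-1\pmod6$. Then the restriction $\tau$ of $\tau(s,t)$ to $\Gamma$ is not simplicial.
Hence, for every $\rho$, a divisorial ideal $I\simeq I(\tau,\rho)$ has no Zariski decomposition, and $R_s(I)$ is not Noetherian.
\end{Theorem}

\proof
We also write $\tau$ for the cocycle on $\Gamma_0$. Let $\gamma\in\Gamma_0$. Since $\Gamma$ is normal, the function
\[
v\longmapsto\varphi_\tau(\gamma v)-(\tau_\gamma,\gamma v)
\]
is a concave $\tau$-function for $\Gamma$. So it is at least $\varphi_\tau$. Applying this also to $\gamma^{-1}$, we see that
it is equal to $\varphi_\tau$.

Suppose that $\tau$ is simplicial. By the above, $\Gamma_0$ permutes the leaves and the pieces, and
$u_{\gamma S}=\gamma*u_S$ for all $\gamma\in\Gamma_0$. We shall find a word $\gamma$ as in (F2) which has a fixed point
for the affine action. If there is no leaf, then $\gamma=A$ will do.

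Otherwise, let $\ell$ be a leaf. We claim that $\ell$ contains no center of a half-turn of $\Gamma_0$.
If it did, the half-turn would preserve $\ell$, and the stabilizer of $\ell$ would be infinite dihedral.
Two consecutive centers $p$, $p'$ on $\ell$ are inequivalent under this dihedral group.
On the other hand, there is only one cone point. So $\delta p=p'$ for some $\delta\in\Gamma_0$.
The leaves $\delta\ell$ and $\ell$ meet, hence $\delta\ell=\ell$. This is a contradiction.

Therefore $\ell$ projects to a simple closed curve on the punctured torus. Its holonomy is hyperbolic, so the curve is
neither null-homotopic nor homotopic to the puncture. After replacing $\ell$ by a translate, we find a word $\gamma$ as in
(F2) which translates along $\ell$. It preserves each piece $S$ adjacent to $\ell$. So it fixes $u_S$.

Since $\gamma$ has a fixed point, we have $\xi_\gamma=u-\gamma u\gamma^{-1}$ for some $u\in N_\R$.
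Hence $\tr(\xi_\gamma\gamma)=0$. In other words, the coefficient of $\epsilon$ in the trace of the word $\gamma$ is zero.
This contradicts (F2) and Lemma~\ref{markov}.

The last assertion follows from Theorem~\ref{main}.
\qed

\begin{Remark}
\begin{rm}
The classes of the $\tau(s,t)$ span a plane in $H^1(\Gamma,M_\R)$. Indeed, $s$ and $t$ can be recovered from the
derivatives of the traces, and restriction to a subgroup of finite index is injective on real cohomology.
The rays given by Theorem~\ref{example} are dense in this plane.
Each of them is a limit of Noetherian rays, by Corollary~\ref{curvecx}.

Theorem~\ref{main} holds for every $\Gamma$, but Theorem~\ref{example} uses the arithmetic of one group.
We do not prove that every $\Gamma$ has an integral cocycle which is not simplicial.
We also do not treat Tsuchihashi cusps whose cone is not a light cone.
\end{rm}
\end{Remark}

\section{Passing to projective threefolds}\label{sec6}

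Let $D$ be a big divisor on a smooth projective variety $X$. A {\em Zariski decomposition} of $D$ consists of a
projective birational morphism $\mu:X'\to X$ with $X'$ normal, and an equality $\mu^*D=P+Q$ of $\R$-Cartier divisors.
Here $P$ is nef, $Q$ is effective, and
\[
H^0(X',\lfloor nP\rfloor)=H^0(X',n\mu^*D)\qquad(n>0).
\]

\begin{Corollary}
Each cocycle in Theorem~\ref{example} gives a big Cartier divisor on a smooth complex projective threefold which has no
Zariski decomposition.
\end{Corollary}

\proof
An isolated analytic singularity is the germ of an algebraic variety (Artin~\cite{Art1}, \cite[Theorem 3.8]{Art2}).
A finite module over the completion of a henselian local ring, which is locally free on the punctured spectrum,
comes from the henselian ring (Elkik~\cite[Th\'eor\`eme 3]{Elk}).
We apply these results to $R$ and $I(\tau,1)$. Then we compactify, and resolve the other singular points.

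We obtain a normal projective threefold $W$ with one singular point $w$, whose analytic local ring is $R$.
We also obtain an effective Weil divisor $B$ such that the ideal $J=\cO_W(-B)_w$ satisfies $JR\simeq I(\tau,1)$.

Take a resolution $p:X\to W$ which is an isomorphism away from $w$, and which has a $p$-ample anti-effective
exceptional divisor. Let $B'$ be the strict transform of $B$. Choose an effective exceptional divisor $F$ and a very ample
divisor $H$ on $W$ such that $p^*H-B'-F$ is ample. Then $D=p^*H-B'$ is big, and
\[
p_*\cO_X(nD)=\cO_W(nH-nB).
\]

Let $n\gg0$. By Serre vanishing on $X$, the sheaf $p_*\cO_X(n(D-F))$ is $0$-regular with respect to $H$.
It is a subsheaf of $\cO_W(nH-nB)$, and the quotient is supported at $w$.
So $\cO_W(nH-nB)$ is also $0$-regular. Hence it is generated by global sections.

Suppose that $\mu^*D=P+Q$ is a Zariski decomposition. Let $F'$ be the restriction of $\mu^*B'+Q$ over
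$\Spec\cO_{W,w}$. It is effective, and $-F'$ is nef.

By global generation, every $x\in J^{(n)}$ satisfies $\dv(x)\ge nF'$ when $n\gg0$.
Taking powers of $x$, we get the same for all $n$. The converse holds because $F'\ge\mu^*B'$.
So $F'$ gives a Zariski decomposition of $J$. This contradicts Proposition~\ref{nec} and Theorem~\ref{example}.
\qed

\end{document}
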